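\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title{Linear symmetrization of SQG vortices: depletion to infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the surface quasi-geostrophic (SQG) equation, and its generalizations with stream function $\Lambda^{-\beta}\theta$, $0<\beta<2$, linearized around smooth monotone vortices. We prove that, apart from finitely many eigenmodes, the non-radial part of a smooth localized perturbation decays in $H^{-s}$ at the optimal rate $t^{-s}$ for every $s$, and is expelled from the center of the vortex to infinite order.

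For analytic vortices we find the sharp law of this depletion. In the SQG case the $L^2$ norm left in the disc of radius $R$ is at most $\exp(-(S_\ast+o(1))/R)$, with an explicit constant $S_\ast$ which cannot be improved for generic analytic data. This contrasts with the power laws known for the Euler equation. The proof develops the analysis of the spectral density function by Ionescu and Jia.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

We consider the active scalar equations
\begin{equation}\label{gsqg}
\partial_t\vartheta+\mathbf u\cdot\nabla\vartheta=0,\qquad \mathbf u=-\nabla^\perp\Lambda^{-\beta}\vartheta,\qquad \Lambda=(-\Delta)^{1/2},
\end{equation}
for $(t,x)\in[0,\infty)\times\R^2$. The value $\beta=2$ gives the Euler equation. The value $\beta=1$ gives the SQG equation, a model for the surface temperature of a rotating stratified fluid \cite{CMT,Held}. Every radial function is a steady state, and a basic question is whether a perturbed vortex becomes circular again.

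For the Euler equation the linearized problem is well understood. The perturbation winds into a spiral and its velocity decays. It also leaves a neighborhood of the center, where the shear is too weak to mix. This second effect, called \emph{depletion}, was predicted by Bassom--Gilbert \cite{BG} for vortices and by Bouchet--Morita \cite{BM} for shear flows. It was proved by Wei--Zhang--Zhao \cite{WZZ} for shear flows, and by Bedrossian--Coti Zelati--Vicol \cite{BCV} and Ionescu--Jia \cite{IJ} for vortices. Recent work gives optimal bounds for non-monotonic shear flows \cite{BCJ} and treats the symmetric dipole \cite{DJ}. The depletion bounds in \cite{WZZ,BCV,IJ,BCJ} are finite powers of the distance to the critical point.

Much less is known for $\beta<2$. The stability of SQG vortices has been studied numerically \cite{Carton}, smooth rotating solutions near radial ones were constructed in \cite{CCG}, and unstable vortices in \cite{CFMS}. We know of no earlier theorem on damping or depletion for a smooth vortex with a nondegenerate center. We prove both in the whole range $0<\beta<2$.

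\subsection{Motivation and the spectral density function}
Ionescu and Jia \cite{IJ} proposed to estimate the spectral density function of the linearized operator instead of a profile of the solution. Its smoothness in the spectral parameter gives damping, and its size near the end of the spectrum gives depletion. Their key observation is that the nonlocal term is not a perturbation near the center. In the variable $v=\log r$ it acts as a potential close to $8$ on a long interval. Once this potential is included in the main operator, the Green's function of the $k$-th mode decays at the rate $\sqrt{k^2+8}$ instead of $|k|$.

We follow this idea. For $\beta<2$ the Rayleigh equation is no longer a differential equation in $r$, but the potential barrier reappears in the frequency variable. Near the center the linearized operator is modeled, up to constants, by
\begin{equation}\label{model}
|x|^2+q\Lambda^{-\beta},\qquad\text{that is, by}\qquad-\Delta_\xi+q|\xi|^{-\beta},
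\end{equation}
where $q>0$, and $q=8$ for Euler. For SQG this is the Schr\"odinger operator with a repulsive Coulomb potential. The part of the solution which ends up at radius $R$ has energy $R^2$ for \eqref{model}. It must therefore tunnel from the bounded frequencies of the data to the frequency
\begin{equation}\label{xistar}
\xi_\ast:=(q/R^2)^{1/\beta}.
\end{equation}
This suggests that its size is given by Gamow's barrier penetration factor \cite{Gamow}. We prove that this is so.

\subsection{Main equations and assumptions on the vortex}
Let $(r,\phi)$ be polar coordinates. For a radial steady state $\Theta$ set
\[
d:=-\Theta'/r,\qquad \Omega:=-(\Lambda^{-\beta}\Theta)'/r .
\]
Thus $\Omega$ is the angular velocity. The linearization of \eqref{gsqg} around $\Theta$ is
\begin{equation}\label{lin}
\partial_t\theta+\partial_\phi(\Omega\theta-d\psi)=0,\qquad\psi=\Lambda^{-\beta}\theta .
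\end{equation}

\begin{assumption}\label{ass}
We have $0<\beta<2$, $\Theta(\infty)=0$, and $d=w^2$, where $w$ is a positive radial function in the Schwartz class $\Sc=\Sc(\R^2)$. Moreover $\Omega'(r)<0$ for $r>0$ and $\Omega''(0)<0$.
\end{assumption}

The conditions on $\Omega$ hold whenever $d$ is nonincreasing, see \eqref{lift}. The Gaussian vortex is an example. We write
\[
\Omega_0:=\Omega(0),\qquad b:=\Omega_0-\Omega,\qquad a:=|\Omega''(0)|/2,\qquad q:=d(0)/a .
\]

The radial part of $\theta$ does not evolve, so we remove it. Let $X_k\subset L^2(\R^2)$ consist of the functions $f(r)e^{ik\phi}$, and let $X:=\bigoplus_{k\neq0}X_k$. Define the bounded self-adjoint operators
\[
K:=w\Lambda^{-\beta}w,\qquad L:=\Omega-K,\qquad T:=\Omega_0-L=b+K\geq0 .
\]
With $\theta=wg$, equation \eqref{lin} becomes $\partial_tg+L\partial_\phi g=0$. Hence the component of $g$ in $X_k$ is
\begin{equation}\label{evol}
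g_k(t)=e^{-ik\Omega_0t}e^{iktT}g_{0,k}.
\end{equation}
Let $X^p\subset X$ be the closed span of the eigenfunctions of $T$, let $P$ be the orthogonal projection onto $X^p$, and let $X^c:=X\ominus X^p$. The \emph{spectral density function} of $g\in X^c$ is
\[
\Pi_g(\lambda):=\frac{d}{d\lambda}\one_{(-\infty,\lambda]}(T)g .
\]
The center of the vortex corresponds to $\lambda=0$, and spatial infinity to $\lambda=\Omega_0$. Finally, with $\|\cdot\|$ the $L^2$ norm and $D=-i\nabla$, we set
\[
A:=i(x\cdot\nabla+1),\qquad \|g\|_{(m)}:=\|\la x\ra^mg\|+\|\la D\ra^mg\|+\|\la A\ra^mg\|,
\]
\[
m_k:=2^{-\beta}\,\Gamma\Big(\frac{|k|+1}2-\frac\beta4\Big)^2\Big/\,\Gamma\Big(\frac{|k|+1}2+\frac\beta4\Big)^2\approx|k|^{-\beta}.
\]

\subsection{Main results}
Assumption \ref{ass} is in force throughout. Our first theorem describes the spectrum.

\begin{theorem}\label{th1}
(i) \emph{Eigenfunctions.} The space $X^p$ is finite dimensional and contained in $\Sc$. There is no eigenfunction in $X_k$ if
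\begin{equation}\label{crit}
m_k\,r^{\beta+1}w'(r)^2<\beta|\Omega'(r)|\qquad\text{for all }r>0 .
\end{equation}

(ii) \emph{The spectral density function.} On $X^c$ the spectrum of $T$ is $[0,\Omega_0]$ and is purely absolutely continuous. If $g\in\Sc\cap X^c$ and $s>j+1$, then $\la A\ra^{-s}\Pi_g\in C^j(\R;L^2)$. In particular $\Pi_g$, as a distribution in $x$, vanishes to infinite order at both ends of the spectrum.
\end{theorem}

The next theorem gives damping and depletion.

\begin{theorem}\label{th2}
Let $\theta$ solve \eqref{lin} with $\theta(0)=wg_0$ and $g_0\in\Sc\cap X^c$. For all $s,N\geq0$ there is $m$ such that the following bounds hold for $t\geq0$.

(i) \emph{Damping.} We have
\begin{equation}\label{damp}
\|\theta(t)\|_{H^{-s}}+\|\psi(t)\|_{H^{\beta-s}}\lesssim_s\la t\ra^{-s}\|g_0\|_{(m)}.
\end{equation}
If $g_0\neq0$, both norms on the left are also at least $c(g_0,s)\la t\ra^{-s}$, with $c(g_0,s)>0$.

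(ii) \emph{Depletion to infinite order.} For all $R>0$,
\begin{equation}\label{depl}
\|\theta(t)\|_{L^2(|x|\leq R)}\lesssim_N\big(R^N+\la t\ra^{-N}\big)\|g_0\|_{(m)}.
\end{equation}
\end{theorem}

To state the sharp form of depletion we assume in addition that
\begin{equation}\label{analytic}
\begin{gathered}
w\text{ extends holomorphically to a strip }\{|\Im z|<\sigma_0\}\subset\mathbb C^2,\\
\text{in which }\la\Re z\ra^mw(z)\text{ is bounded for every }m.
\end{gathered}
\end{equation}
Let $\mathcal A_\sigma$ be the Hilbert space with norm $\|e^{\sigma|D|}g\|$, and define
\begin{equation}\label{Sstar}
\varkappa:=\frac2\beta-1,\qquad S_\ast:=q^{1/\beta}\int_0^1\sqrt{y^{-\beta}-1}\,dy .
\end{equation}

\begin{theorem}\label{th3}
For $g_0\in X$ let $\theta^c$ solve \eqref{lin} with $\theta^c(0)=w(1-P)g_0$. Then the limit $\mathcal M(R):=\lim_{t\to\infty}\|\theta^c(t)\|_{L^2(|x|\leq R)}$ exists. If \eqref{analytic} holds and $g_0\in X\cap\mathcal A_\sigma$ for some $\sigma>0$, then
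\begin{equation}\label{gamow}
\limsup_{R\to0}R^{\varkappa}\log\mathcal M(R)\leq-S_\ast .
\end{equation}
For each $k\neq0$ and $\sigma>0$, equality holds for all $g_0$ in a dense $G_\delta$ subset of $X_k\cap\mathcal A_\sigma$.
\end{theorem}

\subsection{Remarks on the main theorems}

(i) For SQG we have $\varkappa=1$ and $S_\ast=\pi d(0)/|\Omega''(0)|$. For the Gaussian vortex $\Theta=e^{-r^2/2}$ this gives $S_\ast=\frac83\sqrt{2\pi}$.

(ii) Depletion is entirely due to the nonlocal term. Without it $\|\theta(t)\|_{L^2(|x|\leq R)}$ is constant in time. For $\beta=2$ the integral in \eqref{Sstar} diverges logarithmically, in agreement with the power law of \cite{IJ}.

(iii) Taking $s=\beta$ in \eqref{damp}, for $\theta$ and for $\partial_\phi\theta$, shows that $\psi$ and the radial velocity $x\cdot\mathbf u=\partial_\phi\psi$ of the perturbation decay like $t^{-\beta}$ in $L^2$. The full velocity decays like $t^{1-\beta}$ when $\beta>1$.

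(iv) The space $X^p$ always contains the translation modes $x_jw$. We do not know whether it can be larger. Condition \eqref{crit} holds for all large $|k|$, so $X^p$ plays no role for data with enough rotational symmetry. In Section \ref{sec:ex} we give SQG vortices for which \eqref{crit} holds for every $|k|\geq2$. For these, Theorem \ref{th2} applies to all even $g_0\in\Sc\cap X$.

(v) All our results concern the linearized equation. Nonlinear stability is not addressed.

\subsection{Main ideas of the proofs}
As in \cite{IJ}, we keep the nonlocal term in the main operator at the center. We show that $T=b+K$ is hypoelliptic there, although $b$ alone is not. Smooth data then carry only $O(\lambda^\infty)$ spectral mass near $\lambda=0$. This is the step which needs $\beta<2$. Because of it we can afford any polynomial loss in $1/\lambda$ in the rest of the argument.

To prove smoothness of $\Pi_g$ we commute the equation with Fourier multipliers in $v=\log r$. Along a spiral the nonlocal term has size $t^{-\beta}$, which is not integrable when $\beta\leq1$. We therefore use the sign of the commutator, following Mourre \cite{Mourre}, Jensen--Mourre--Perry \cite{JMP} and Hunziker--Sigal--Soffer \cite{HSS}. This method was brought to monotone shear flows by Grenier--Nguyen--Rousset--Soffer \cite{GNRS}. The regularity of eigenfunctions is proved in the spirit of \cite{Cat}.

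For Theorem \ref{th3} we conjugate $T$ by exponential weights in frequency. A weight slightly flatter than the tunneling rate gives the upper bound, as in Agmon's method \cite{Agmon}. A slightly steeper one gives a Carleman estimate and the lower bound. For Schr\"odinger operators with slowly decaying repulsive potentials, the rapid vanishing of the spectral measure at zero is due to Yafaev \cite{Yaf} and Nakamura \cite{Nak}. Our operator is nonlocal in both $x$ and $\xi$, and we do not use their results.

\subsection{Organization of the paper}
Section \ref{sec:pre} collects kernel and commutator bounds. Section \ref{sec:ends} treats the two ends of the spectrum. In Section \ref{sec:spec} we study the eigenvalues and prove a coercive bound, and Section \ref{sec:ex} contains an explicit example. Sections \ref{sec:I} and \ref{sec:II} give the bounds on the spectral density function. The theorems are proved in Section \ref{sec:proofs}.

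\section{Preliminaries on kernels and commutators}\label{sec:pre}

\subsection{Notation and bounds on the vortex}
We write $\la x\ra=(1+|x|^2)^{1/2}$ and use the unitary Fourier transform. In an operator identity, $O(\epsilon)$ is an operator of norm $\lesssim\epsilon$. We pass from kernel bounds to operator bounds by Schur's test. Implied constants may depend on $\beta$ and $\Theta$.

Let $\Lambda_n$ be the operator $\Lambda$ acting on radial functions in $\R^n$. Bochner's relation \cite[Chapter IV]{SW} gives $\Lambda^{-\beta}(Yf)=Y\Lambda_{n+2j}^{-\beta}f$ when $f$ is radial and $Y$ is a homogeneous harmonic polynomial of degree $j$ on $\R^n$. Applying this twice with $j=1$, we find
\begin{equation}\label{lift}
\Omega=\Lambda_4^{-\beta}d,\qquad -\Omega'/r=\Lambda_6^{-\beta}(-d'/r).
\end{equation}
Both sources are Schwartz functions with positive integral. With Assumption \ref{ass} this gives
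\begin{equation}\label{Om}
\Omega\approx\la r\ra^{\beta-4},\qquad b\approx r^2\la r\ra^{-2},\qquad rb'\approx b\Omega,\qquad|\partial^\alpha\Omega|\lesssim_\alpha\la r\ra^{\beta-4-|\alpha|}.
\end{equation}
Herbst \cite{Herbst} proved that $|x|^{-\beta/2}\Lambda^{-\beta/2}$ has norm $2^{-\beta/2}\Gamma(\frac{n-\beta}4)/\Gamma(\frac{n+\beta}4)$ on $L^2(\R^n)$ for $0<\beta<n$. Taking $n=2+2|k|$ we obtain
\begin{equation}\label{hardy}
\la\Lambda^{-\beta}f,f\ra\leq m_k\||x|^{\beta/2}f\|^2,\qquad f\in X_k .
\end{equation}

If $f_1,f_2$ are bounded and decay rapidly, then $f_1\Lambda^{-\beta}f_2$ is compact on $L^2$. In particular $K$ is compact, and the essential spectrum of $T$ is $[0,\Omega_0]$. In the Fourier variable, $T-\Omega_0$ has the kernel
\begin{equation}\label{ker}
T(\xi,\eta)=-\frac{\widehat\Omega(\xi-\eta)}{2\pi}+K(\xi,\eta),\qquad K(\xi,\eta)=\int\frac{\widehat w(\xi-\zeta)\widehat w(\zeta-\eta)}{(2\pi)^2|\zeta|^\beta}\,d\zeta .
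\end{equation}
By \eqref{Om}, $|T(\xi,\eta)|\lesssim_N\la\xi-\eta\ra^{-N}$. For a real weight $\varphi$ and $U=e^{\varphi(D)}u$, symmetrizing the kernel gives
\begin{equation}\label{ims}
\Re\la e^{\varphi(D)}Tu,U\ra=\la TU,U\ra+\iint T(\xi,\eta)\big[\cosh(\varphi(\xi)-\varphi(\eta))-1\big]\widehat U(\eta)\overline{\widehat U(\xi)}\,d\xi d\eta .
\end{equation}

\subsection{Commutators in the logarithmic variable}
With $w_1:=rw'$ we have
\begin{equation}\label{C}
\CC:=i[T,A]=rb'+\beta K+w_1\Lambda^{-\beta}w+w\Lambda^{-\beta}w_1 .
\end{equation}
Write $g\in X_k$ as $r^{-1}G(v)e^{ik\phi}$ with $v=\log r$. Then $A=i\partial_v$. The operator $|x|^{-\beta/2}\Lambda^{-\beta}|x|^{-\beta/2}$ commutes with dilations, so by \eqref{hardy} it equals $\mathfrak m_k(A)$ for a function $0\leq\mathfrak m_k\leq m_1$. Thus $K=\tilde w\,\mathfrak m_k(A)\tilde w$, where $\tilde w=r^{\beta/2}w$.

Both $\tilde w$ and $\partial_vb$ are Schwartz functions of $v$. Hence, in the spectral representation of $A$, the kernel of $\CC$ satisfies
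\begin{equation}\label{Cker}
|\CC(y,y')|\lesssim_N\la y-y'\ra^{-N},\qquad\text{uniformly in }k .
\end{equation}
In particular all iterated commutators of $T$ with $A$ are bounded. Duhamel's formula and Fourier inversion then give, for integers $m\geq0$,
\begin{equation}\label{prop}
\|\la A\ra^me^{-itT}f\|\lesssim_m\la t\ra^m\|\la A\ra^mf\|,\qquad\|\la A\ra^m\rho(T)f\|\lesssim_m\|\rho\|_{H^{m+1}(\R)}\|\la A\ra^mf\|.
\end{equation}

\begin{lemma}\label{comm}
Let $\gamma>0$ be smooth with $|\gamma'(y)|\leq N\gamma(y)/\la y\ra$, and let $F'=\gamma^2$. For $\tau\geq1$ and $y_0\in\R$ set $\gamma_\tau=\gamma((A-y_0)/\tau)$ and $F_\tau=\tau F((A-y_0)/\tau)$. Then, with constants depending only on $N$,
\[
i[T,F_\tau]=\gamma_\tau\big(\CC+O(\tau^{-1})\big)\gamma_\tau,\qquad[T,\gamma_\tau]=O(\tau^{-1})\gamma_\tau .
\]
If $B$ is a fixed finite rank orthogonal projection with range in $\Sc$, then also $[B,\gamma_\tau]=O(\tau^{-1})\gamma_\tau$.
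\end{lemma}

\begin{proof}
The hypothesis gives $|\gamma(z)/\gamma(z')-1|\lesssim|z-z'|\la z-z'\ra^{2N}$. The kernel of $i[T,F_\tau]$ is $\CC(y,y')$ times the mean of $\gamma_\tau^2$ over $[y,y']$. This mean equals
\[
\gamma_\tau(y)\gamma_\tau(y')\big(1+O(\tau^{-1}\la y-y'\ra^{4N+2})\big),
\]
and \eqref{Cker} gives the first identity. The second follows in the same way from the divided difference of $\gamma_\tau$. The kernel of $[B,\gamma_\tau]\gamma_\tau^{-1}$ is $B(y,y')(1-\gamma_\tau(y)/\gamma_\tau(y'))$, whose Hilbert--Schmidt norm is $O(\tau^{-1})$.
\end{proof}

\section{Bounds at the two ends of the spectrum}\label{sec:ends}

We begin with the center of the vortex, where $K$ cannot be neglected.

\begin{lemma}\label{center}
For $g\in L^2$ and integers $N\geq0$,
\begin{equation}\label{hypo}
\|b^{1/2}g\|^2+\|g\|_{H^{-\beta/2}}^2\lesssim\la Tg,g\ra,\qquad\|g\|_{H^{-N\beta}}\lesssim_N\|T^Ng\| .
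\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty$ equal $1$ near $0$. Then $\|(1-\chi)g\|\lesssim\|b^{1/2}g\|$. Since $\chi/w$ is smooth,
\[
\|\chi g\|_{H^{-\beta/2}}^2\lesssim\|wg\|^2_{H^{-\beta/2}}\leq\la Kg,g\ra .
\]
This proves the first bound.

Next use \eqref{ims} with $u=g$ and $e^{\varphi}=(M^2+|\xi|^2)^{-s/2}$, where $M\geq1$. The bracket in \eqref{ims} is $\lesssim_s\la\xi-\eta\ra^{C_s}(M+|\xi|)^{-1}(M+|\eta|)^{-1}$. So the double integral is $\lesssim_s M^{\beta-2}\|U\|^2_{H^{-\beta/2}}$. Since $\beta<2$, it is absorbed by $\la TU,U\ra$ for large $M$. We obtain
\[
\|g\|_{H^{-s-\beta/2}}\lesssim_s\|Tg\|_{H^{-s+\beta/2}} .
\]
Iterating with $s=(j+1/2)\beta$, $0\leq j<N$, proves the second bound.
\end{proof}

At the other end $K$ is a compact perturbation even relative to $\Omega$.

\begin{lemma}\label{infty}
The kernel of $L$ in $X$ is finite dimensional. Let $P_0$ be the orthogonal projection onto it. If $e\in X$ and $\la x\ra^{4N}e\in L^2$, then $e=P_0e+L^Nf$ with $\|f\|\lesssim_N\|\la x\ra^{4N}e\|$.
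\end{lemma}

\begin{proof}
Write $L=\Omega^{1/2}(1-\tilde K)\Omega^{1/2}$. The operator $\tilde K=\Omega^{-1/2}K\Omega^{-1/2}$ is compact and self-adjoint, and $\la x\ra^m\tilde K$ is bounded for all $m$. Hence $\ker L=\Omega^{-1/2}\ker(1-\tilde K)$ is finite dimensional and consists of rapidly decaying functions.

If $e\perp\ker L$, the Fredholm alternative gives $f'$ with $f'=\tilde Kf'+\Omega^{-1/2}e$ and $\|f'\|\lesssim\|\Omega^{-1/2}e\|$. Put $f=(1-P_0)\Omega^{-1/2}f'$. Then $Lf=e$. Since $\Omega^{-1/2}\lesssim\la x\ra^2$, we have $\|\la x\ra^mf\|\lesssim_m\|\la x\ra^{m+4}e\|$. The lemma follows by iteration.
\end{proof}

Let $\delta(\lambda):=\operatorname{dist}(\lambda,\{0,\Omega_0\})$. The first lemma, by duality, and the second give
\begin{equation}\label{flat}
\|\one_{\{\delta(T)\leq h\}}g\|\lesssim_Nh^N\|g\|_{(4N)},\qquad g\in\Sc\cap X,\quad P_0g=0 .
\end{equation}

\section{Spectrum of the linearized operator}\label{sec:spec}

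\begin{lemma}\label{mourre}
There are $c_0,\delta_0>0$ and $e_1,\dots,e_J\in\Sc\cap X$ with the following properties. Let $\lambda\in[0,\|T\|]$, $\delta=\delta(\lambda)>0$, $g\in X$ and $\|g\|=1$.

(i) If $\|(T-\lambda)g\|\leq c_0\delta$, then $\la\CC g,g\ra\geq c_0\delta^2-\sum_j|\la g,e_j\ra|^2$.

(ii) If $\delta\leq\delta_0$ and $\|(T-\lambda)g\|\leq\delta^3$, then $\la\CC g,g\ra\geq c_0\delta^2/2$.
\end{lemma}

\begin{proof}
By \eqref{C} and Cauchy--Schwarz,
\[
\CC\geq rb'+\tfrac\beta2K-\tfrac2\beta w_1\Lambda^{-\beta}w_1 .
\]
The function $w_1(rb')^{-1/2}$ is bounded and decays rapidly. So the last term, multiplied on both sides by $(rb')^{-1/2}$, is compact. We approximate it within $1/2$ by a finite rank operator built from functions in $C_0^\infty(\R^2\setminus\{0\})\cap X$. This gives $c>0$ and functions $e_j$ such that
\[
\la\CC g,g\ra\geq c\,Q(g)-\sum_j|\la g,e_j\ra|^2,\qquad Q(g):=\la(b\Omega+K)g,g\ra .
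\]
Since $TL=b\Omega-bK+K\Omega-K^2$ and $\|Kg\|^2\lesssim Q(g)\lesssim1$, we have $|\la TLg,g\ra|\lesssim Q(g)^{1/2}$. On the other hand
\[
\la TLg,g\ra=\lambda(\Omega_0-\lambda)+O(\|(T-\lambda)g\|).
\]
Thus $Q(g)\gtrsim\delta^2$ if $\|(T-\lambda)g\|/\delta$ is small enough, which proves (i).

For (ii), suppose first that $\lambda=\delta$. By \eqref{hypo}, $|\la g,e_j\ra|\lesssim\|T^2g\|\lesssim\delta^2$. If instead $|\lambda-\Omega_0|=\delta$, then $\|P_0g\|\leq\delta^2$, and Lemma \ref{infty} gives $|\la g,e_j\ra|\lesssim\|P_0g\|+\|L^2g\|\lesssim\delta^2$. In both cases the sum in (i) is $O(\delta^4)$.
\end{proof}

\begin{proposition}\label{eig}
The conclusions of Theorem \ref{th1}(i) hold. Moreover $T$ has no eigenvalue in $[0,\delta_0]$.
\end{proposition}

\begin{proof}
Let $Tf=\lambda f$ with $\|f\|=1$. We may assume that $f$ lies in one space $X_k$. We use Lemma \ref{comm} with $y_0=0$ and with $\gamma$ such that $F$ is bounded. Since $\la[T,F_\tau]f,f\ra=0$, the function $z=\gamma_\tau f$ satisfies
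\begin{equation}\label{vir}
|\la\CC z,z\ra|\lesssim\tau^{-1}\|z\|^2,\qquad\|(T-\lambda)z\|\lesssim\tau^{-1}\|z\| .
\end{equation}

{\bf Step 1: counting eigenvalues.} Take $\gamma=\la y\ra^{-1}$ and let $\tau\to\infty$. We get $\la\CC f,f\ra=0$. By Lemma \ref{mourre}(ii) there are no eigenvalues with $0<\delta(\lambda)\leq\delta_0$. An infinite orthonormal sequence of eigenfunctions with $\delta(\lambda)\geq\delta_0$ would converge weakly to $0$ and contradict Lemma \ref{mourre}(i). Also $\ker T=\{0\}$ by \eqref{hypo}, and $\ker L$ is finite dimensional. Hence $\dim X^p<\infty$.

Completing the square in \eqref{C} and using \eqref{hardy} gives, on $X_k$,
\[
\CC\geq rb'-\beta^{-1}w_1\Lambda^{-\beta}w_1\geq rb'-\beta^{-1}m_kr^\beta w_1^2 .
\]
Under \eqref{crit} the right side is positive for $r>0$, which is incompatible with $\la\CC f,f\ra=0$.

{\bf Step 2: regularity.} Suppose $\delta(\lambda)>0$. Take $\gamma=\la y\ra^m\la\epsilon y\ra^{-m-1}$, and fix $\tau$ large independently of $\epsilon\in(0,1)$. Then \eqref{vir} and Lemma \ref{mourre}(i) give
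\[
\|z\|^2\lesssim_\lambda\sum_j|\la f,\gamma_\tau e_j\ra|^2\lesssim_m1 .
\]
Letting $\epsilon\to0$ shows that $\la A\ra^mf\in L^2$ for all $m$. So $f$ is smooth away from the origin.

For any eigenvalue we have $f=-(b-\lambda)^{-1}Kf$ outside the circle $\{b=\lambda\}$. This circle avoids the origin, and is empty if $\lambda\geq\Omega_0$. The operator $K$ maps $H^s$ into $\la x\ra^{-m}H^{s+\beta}$ for all $s,m\geq0$. Bootstrapping with \eqref{Om} gives $f\in\Sc$.
\end{proof}

The following coercive bound plays the role of the limiting absorption principle in \cite{IJ}.

\begin{proposition}\label{coer}
There are $c,C>0$ such that, for $\lambda\in(0,\Omega_0)$, $\delta=\delta(\lambda)$ and $g\in X$,
\begin{equation}\label{coercive}
\la\CC g,g\ra+C\delta^{-6}\big(\|(T-\lambda)g\|^2+\|Pg\|^2\big)\geq c\delta^2\|g\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\|g\|=1$. Since $\CC$ is bounded, it suffices to find $c'>0$ such that $\la\CC g,g\ra\geq c'\delta^2$ whenever $\|(T-\lambda)g\|+\|Pg\|\leq c'\delta^3$. For $\delta\leq\delta_0$ this is Lemma \ref{mourre}(ii).

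If it fails for $\delta\geq\delta_0$, there are unit vectors $g_n$ and $\lambda_n\to\lambda$ with
\[
(T-\lambda_n)g_n\to0,\qquad Pg_n\to0,\qquad\limsup\la\CC g_n,g_n\ra\leq0 .
\]
Any weak limit of $g_n$ lies in $\ker(T-\lambda)\cap X^c=\{0\}$. This contradicts Lemma \ref{mourre}(i).
\end{proof}

\section{An explicit family of SQG vortices}\label{sec:ex}

\begin{proposition}
Let $\beta=1$ and $d=3\la r\ra^{-5}e^{-\epsilon r^2}$, with $\epsilon>0$ small. Then Assumption \ref{ass} and \eqref{analytic} hold, and \eqref{crit} holds for every $|k|\geq2$.
\end{proposition}

\begin{proof}
Only \eqref{crit} needs proof. For $\epsilon=0$ we have $\Theta=\la r\ra^{-3}$ and $\Lambda^{-1}\Theta=\la r\ra^{-1}$, so $|\Omega'|=3r\la r\ra^{-5}$. Turning on $\epsilon$ changes $d'/r$ by $O(\epsilon^{1/4}\la r\ra^{-13/2})$. The kernel of $\Lambda_6^{-1}$ is a multiple of $|x|^{-5}$, so \eqref{lift} gives $|\Omega'|=3r\la r\ra^{-5}(1+O(\epsilon^{1/4}))$ uniformly in $r$. Therefore
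\[
\frac{r^2w'(r)^2}{|\Omega'(r)|}=(1+O(\epsilon^{1/4}))\,r^3\Big(\frac5{2\la r\ra^2}+\epsilon\Big)^2e^{-\epsilon r^2}\leq\frac{75\sqrt3}{64}+O(\epsilon^{1/4}).
\]
Now $75\sqrt3/64<2.03$ and $m_k\leq m_2=\frac12\Gamma(5/4)^2/\Gamma(7/4)^2<0.487$. The product of these numbers is less than $1$.
\end{proof}

\section{Bounds on the spectral density function I: smoothness}\label{sec:I}

The Fourier transform of $\Pi_g$ in $\lambda$ is, up to a constant, $e^{-itT}g$. We prove smoothness in this form.

\begin{proposition}\label{decay}
For $s\geq0$ and integers $n\geq0$ there is $m$ such that
\begin{equation}\label{dec}
\|\la A\ra^{-s}T^{-n}e^{-itT}g\|\lesssim_{s,n}\la t\ra^{-s}\|g\|_{(m)},\qquad g\in\Sc\cap X^c,\quad t\in\R .
\end{equation}
\end{proposition}

\begin{proof}
By complex conjugation we may take $t\geq0$. We first let $s\geq1$ be an integer.

{\bf Step 1: one spectral window.} Fix $\lambda\in(0,\Omega_0)$. Let $\mu=c\delta^2$ and $\kappa=C\delta^{-6}$ be the coefficients in \eqref{coercive}. Let $\ell=c_1\delta^4$, with $c_1$ so small that $8\kappa\ell^2\leq\mu/4$ and $\ell\leq\delta/2$. Let $\rho$ be supported in $[\lambda-\ell,\lambda+\ell]$ with $|\rho^{(j)}|\lesssim_j\ell^{-j}$. We claim that, for $f\in X^c$ in the domain of all powers of $A$,
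\begin{equation}\label{window}
\|\la A\ra^{-s}e^{-itT}\rho(T)f\|\lesssim_s\delta^{-C_s}\la t\ra^{-s}\|\la A\ra^sf\| .
\end{equation}
For $j\geq0$ define
\[
u_j(t):=e^{-itT}\Big(\frac{T-\lambda}{2\ell}\Big)^j\rho(T)f .
\]
By \eqref{prop}, $\|\la A\ra^su_j(t)\|\lesssim2^{-j}\la j\ra^{s+1}\ell^{-s-1}\la t\ra^s\|\la A\ra^sf\|$. This justifies the sums below.

Choose $\gamma$ as in Lemma \ref{comm}, with $\gamma^2=\la y\ra^{2s-1}$ for $y\leq-1$ and $\gamma^2=\la y\ra^{-2}$ for $y\geq1$. Let $G(y)=\int_y^\infty\gamma^2$. Then $0<G\lesssim\la y\ra^{2s}$, and $G\approx\la y\ra^{2s}$ for $y\leq0$. Set
\[
\mathcal E(t):=\sum_{j\geq0}\Big\la\tau G\Big(\frac{A-\mu t/2}{\tau}\Big)u_j,u_j\Big\ra,\qquad z_j:=\gamma\Big(\frac{A-\mu t/2}{\tau}\Big)u_j .
\]
Lemma \ref{comm} gives
\[
\mathcal E'=\sum_j\Big[\big(\mu/2+O(\tau^{-1})\big)\|z_j\|^2-\la\CC z_j,z_j\ra\Big].
\]
Since $Pu_j=0$ and $(T-\lambda)u_j=2\ell u_{j+1}$, it also gives
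\[
\|Pz_j\|\lesssim\tau^{-1}\|z_j\|,\qquad\|(T-\lambda)z_j-2\ell z_{j+1}\|\lesssim\tau^{-1}\|z_j\| .
\]
We apply \eqref{coercive} to each $z_j$ and sum, to obtain
\[
\mathcal E'\leq\big(-\mu/2+8\kappa\ell^2+O(\tau^{-1}+\kappa\tau^{-2})\big)\sum_j\|z_j\|^2 .
\]
This is nonpositive if $\tau$ is a large multiple of $\delta^{-4}$. From $\mathcal E(t)\leq\mathcal E(0)$ we get
\[
(\mu t/\tau)^{s}\|\one_{\{A\leq\mu t/4\}}u_0(t)\|\lesssim\ell^{-s-1}\|\la A\ra^sf\| .
\]
On $\{A>\mu t/4\}$ we have $\la A\ra^{-s}\lesssim\la\mu t\ra^{-s}$. This proves \eqref{window}.

{\bf Step 2: summation.} Take a partition of unity $\sum_i\rho_i^2=1$ on $(0,\Omega_0)$ by functions as in Step 1, with centers $\lambda_i$ and $\delta_i=\delta(\lambda_i)$. We can arrange that $O(2^{3p})$ indices have $\delta_i\approx2^{-p}$. Let $f_i=T^{-n}\rho_i(T)g$. By \eqref{flat} and \eqref{prop}, for every $N$,
\[
\|\la A\ra^sf_i\|^2\leq\|f_i\|\,\|\la A\ra^{2s}f_i\|\lesssim\delta_i^{N-C_{s,n}}\|g\|_{(4N)}\|g\|_{(2s)} .
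\]
We apply \eqref{window} to $f_i$ and sum over $i$, with $N$ large. This gives \eqref{dec}. The same sum gives the case $s=0$, and the remaining $s$ follow by interpolation.
\end{proof}

\section{Bounds on the spectral density function II: exponential bounds}\label{sec:II}

In this section we assume \eqref{analytic}. Then $\widehat w$ and $\nabla\widehat d$ decay exponentially. The identity $x\Omega=\Lambda^{-\beta}(xd)$ reads $\nabla\widehat\Omega=|\xi|^{-\beta}\nabla\widehat d$. So, for some $\sigma>0$,
\begin{equation}\label{expker}
|\widehat\Omega(\zeta)|\lesssim e^{-\sigma|\zeta|},\qquad|K(\xi,\eta)|\lesssim\la\xi\ra^{-\beta}e^{-\sigma|\xi-\eta|}.
\end{equation}
We abbreviate $e^{\varphi(D)}$ to $e^\varphi$. With $\xi_\ast$ as in \eqref{xistar}, we have $R\xi_\ast=q^{1/\beta}R^{-\varkappa}\to\infty$ as $R\to0$.

\subsection{The upper bound}
\begin{proposition}\label{upper}
For all $\epsilon,\sigma_1>0$ and all sufficiently small $R$,
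\[
\|\one_{[0,aR^2]}(T)g\|\lesssim_\epsilon e^{-(S_\ast-\epsilon)R^{-\varkappa}}\|e^{\sigma_1|D|}g\|,\qquad g\in\mathcal A_{\sigma_1}.
\]
\end{proposition}

\begin{proof}
Choose a smooth $\varpi\geq0$, supported in an interval $[y_1,y_0]\subset(0,1)$, such that $\varpi^2<y^{-\beta}-1$ on $(0,1)$ and $q^{1/\beta}\int\varpi\geq S_\ast-\epsilon$. Define
\[
\varphi(\xi):=R\xi_\ast\int_{|\xi|/\xi_\ast}^\infty\varpi(y)\,dy,\qquad V(\xi):=d(0)\max(|\xi|,y_1\xi_\ast)^{-\beta}.
\]
Then $|\nabla\varphi|\lesssim R$, $|\nabla^2\varphi|\lesssim R/\xi_\ast$ and $V\lesssim R^2$. For some $\epsilon'\in(0,1)$ independent of $R$,
\begin{equation}\label{gap}
V-a|\nabla\varphi|^2\geq(1+2\epsilon')aR^2\,\one_{\{|\xi|\leq y_0\xi_\ast\}} .
\end{equation}

{\bf Step 1: the conjugated operator.} Let $U=e^\varphi u$. In \eqref{ims}, with $\zeta=\xi-\eta$, the bracket equals
\[
\tfrac12(\nabla\varphi(\xi)\cdot\zeta)^2+o(R^2)e^{\sigma|\zeta|/2}.
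\]
By \eqref{expker} and \eqref{hypo}, the kernel $K$ contributes $O(R^2)\la TU,U\ra$ to the double integral. The kernel $\widehat\Omega$ contributes
\[
\tfrac12\sum_{i,j}\big\la(\partial_i\partial_j\Omega)U,(\partial_i\varphi\,\partial_j\varphi)(D)U\big\ra+o(R^2)\|U\|^2 .
\]
Since $\partial_i\partial_j\Omega=-2a\delta_{ij}+O(b^{1/2})$, the sum equals $-a\|\nabla\varphi(D)U\|^2$ up to an error
\[
O(R^2\|b^{1/2}U\|\|U\|)=O\big(R\la TU,U\ra+R^3\|U\|^2\big).
\]
Next, $V\leq d(0)|\xi|^{-\beta}$ and $|w-w(0)|\lesssim b^{1/2}$ give
\[
\|V(D)^{1/2}U\|\leq\|\Lambda^{-\beta/2}wU\|+CR\|b^{1/2}U\|\leq(1+CR)\la TU,U\ra^{1/2}.
\]
Combining these bounds with \eqref{gap}, we obtain
\begin{equation}\label{agmon}
\Re\la e^\varphi Tu,U\ra\geq(1+2\epsilon')aR^2\|\one_{\{|D|\leq y_0\xi_\ast\}}U\|^2-o(R^2)\|U\|^2 .
\end{equation}

{\bf Step 2: the spectral projection.} Let $E=\one_{[0,aR^2]}(T)$. Choose a unit vector $u$ in the range of $E$ with $\|e^\varphi E\|\leq(1+\epsilon'/2)\|U\|$. The vector $Tu$ also lies in this range, and $\|Tu\|\leq aR^2$. Hence the left side of \eqref{agmon} is at most $(1+\epsilon'/2)aR^2\|U\|^2$. For small $R$ it follows that
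\[
\epsilon'\|\one_{\{|D|\leq y_0\xi_\ast\}}U\|^2\leq2\|\one_{\{|D|>y_0\xi_\ast\}}U\|^2\leq2,
\]
because $\varphi=0$ for $|\xi|>y_0\xi_\ast$. Thus $\|Ee^\varphi\|=\|e^\varphi E\|\lesssim_\epsilon1$. The proposition follows, since $\varphi(\xi)\geq\varphi(0)-CR|\xi|$ and $\varphi(0)\geq(S_\ast-\epsilon)R^{-\varkappa}$.
\end{proof}

\subsection{The lower bound}
\begin{proposition}\label{lower}
For $k\neq0$ and $\epsilon>0$ there are $M_1>0$ and a sequence $R\to0$ along which
\[
\big\|\one_{[0,aR^2]}(T)\,\one_{\{|D|\leq M_1\}}\big\|_{X_k\to X_k}\geq e^{-(S_\ast+2\epsilon)R^{-\varkappa}} .
\]
\end{proposition}

\begin{proof}
All functions in this proof belong to $X_k$. For $\eta_0\in(0,1/2)$ let $E$ be the spectral projection of $T$ on the interval $((1-\eta_0)aR^2,aR^2]$.

{\bf Step 1: mass just outside the barrier.} Fix $f_1\in\Sc\cap X_k$ with $\|f_1\|=1$ and $\widehat f_1$ supported in the unit ball. Let $f_\Xi=\Xi f_1(\Xi x)$. By \eqref{Om} and \eqref{hardy}, $\la Tf_\Xi,f_\Xi\ra\leq C_0\Xi^{-\beta}$. So half of the spectral mass of $f_\Xi$ lies in $(0,h_0]$, where $h_0=2C_0\Xi^{-\beta}$.

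Let $h_j=(1-\eta_0)^jh_0$. Some interval $(h_{j+1},h_j]$ carries mass at least $\eta_0(1-\eta_0)^j/2$. Define $R$ by $aR^2=h_j$. Then $\Xi\leq Y\xi_\ast$, where $Y=(2C_0/d(0))^{1/\beta}$ does not depend on $\eta_0$ or $\epsilon$. Letting $\Xi\to\infty$, we obtain a sequence $R\to0$ along which
\begin{equation}\label{mass}
\|\one_{\{|D|\leq Y\xi_\ast\}}E\|\gtrsim_{\eta_0}R .
\end{equation}

{\bf Step 2: the weight.} By smoothing $(y^{-\beta}-1)_+^{1/2}$ and adding a small multiple of $1+y^{-\beta/2}$, we find a function $\varpi$ on $(0,\infty)$ with
\[
\varpi\approx1+y^{-\beta/2},\quad|y\varpi'|\lesssim\varpi,\quad\varpi^2+1-y^{-\beta}\gtrsim1+y^{-\beta},\quad q^{1/\beta}\int_0^{Y+1}\varpi\leq S_\ast+\epsilon .
\]
For $s=|\xi|$ define
\[
p:=R\varpi\Big(\frac{s+M}{\xi_\ast}\Big),\quad\varphi:=-\int_0^sp,\quad W:=\frac q{(s+M)^{\beta}},\quad\nu:=R+(s+M)^{-\beta/2}.
\]
We fix $M$ so large that $\sup p$ is much smaller than $1$ and than the widths of all strips of analyticity used below, for small $R$. From now on constants may depend on $k,\epsilon,M$, but not on $R$ or $\eta_0$. With $\iota=\min(\beta/2,1-\beta/2)$ we have
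\begin{equation}\label{psym}
p\approx\nu,\quad\kappa:=p^2+R^2-W\approx\nu^2,\quad|p'|+\la s\ra^{-2}\lesssim\la s\ra^{-\iota}\nu^2,\quad|\kappa'|\lesssim\la s\ra^{-\iota}\nu^3 .
\end{equation}
We regard $\nu$ and $W$ also as Fourier multipliers, and set
\begin{align*}
\|u\|_\ast&:=\|e^\varphi\nu^2u\|+\|e^\varphi\nu(xu)\|+\|e^\varphi(|x|^2u)\|,\\
\mathcal L(u)&:=\|\la D\ra^{-\iota}e^\varphi\nu^2u\|+\|\la D\ra^{-\iota}e^\varphi\nu(xu)\| .
\end{align*}
The second quantity is of lower order: for each $\epsilon_1>0$ there is $M_1$, independent of $R$, such that
\begin{equation}\label{low}
\mathcal L(u)\leq\epsilon_1\|u\|_\ast+C_{\epsilon_1}\|\one_{\{|D|\leq M_1\}}u\| .
\end{equation}
Indeed, for $|\xi|\geq M_1/2$ we use the factor $\la\xi\ra^{-\iota}$. For $|\xi|\leq M_1/2$ we use $e^{-M_1}\leq e^\varphi\leq1$ on $B_{M_1}$ and the interior estimate
\[
\|\nabla\widehat u\|_{L^2(B_{M_1/2})}\leq\epsilon_2\|\Delta\widehat u\|_{L^2(B_{M_1})}+C_{\epsilon_2}\|\widehat u\|_{L^2(B_{M_1})}.
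\]

{\bf Step 3: a Carleman estimate for the model.} We claim that, if $\la x\ra^2u\in L^2$ and $f:=(|x|^2+W-R^2)u$, then
\begin{equation}\label{carl}
\|u\|_\ast\lesssim\|e^\varphi f\|+\mathcal L(u).
\end{equation}
Let $\chi(s)$ be smooth, equal to $0$ for $s\leq1$ and to $1$ for $s\geq2$. Put $z(s)=\chi(s)s^{1/2}e^{\varphi(s)}\widehat u(s,0)$. On the mode $k$, after this conjugation by $s^{1/2}$, the operator $-\Delta_\xi$ becomes $-\partial_s^2+(k^2-1/4)s^{-2}$. Hence \eqref{psym} gives
\[
z''+2pz'+\kappa z=F,\qquad\|F\|_{L^2(ds)}\lesssim\|e^\varphi f\|+\mathcal L(u).
\]
Integration by parts yields the two identities
\begin{align*}
\|F\|^2&=\|z''+\kappa z\|^2+4\|pz'\|^2-2\int p'|z'|^2-2\int(p\kappa)'|z|^2,\\
\int\kappa p^2|z|^2&=\Re\int(z''+\kappa z)p^2\bar z+\|pz'\|^2+2\Re\int pp'z'\bar z .
\end{align*}
By \eqref{psym}, the integrals containing $p'$ or $(p\kappa)'$ are $O(\mathcal L(u)\|u\|_\ast)$. It follows that
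\[
\|\nu^2z\|^2+\|\nu z'\|^2\lesssim\|F\|^2+\mathcal L(u)\|u\|_\ast .
\]
This controls the first two terms of $\|u\|_\ast$, because their parts in $s\leq2$ are $O(\mathcal L(u))$. The third term is controlled through $|x|^2u=f-(W-R^2)u$. Young's inequality gives \eqref{carl}.

{\bf Step 4: reduction to the model.} Let
\[
\mathcal N:=\sup\{\|u\|_\ast:\ u=Eu,\ \|u\|\leq1\}.
\]
This is finite for small $R$. Indeed, let $\omega_j=\min(|x|^2,j)\one_{\{|x|\geq1\}}$. From $bE=ET-KE$ we get
\[
b(1)\|\omega_jE\|\leq aR^2\|\omega_jE\|+\||x|^2K\|,
\]
so $|x|^2E$ is bounded.

Let $n:=a|x|^2/b$. For $u=Eu$ with $\|u\|\leq1$, and $f$ as in Step 3, we have the identity
\begin{equation}\label{reduce}
af=n(T-aR^2)u+aR^2(n-1)u-(nK-aW)u .
\end{equation}
By \eqref{expker}, $b$ is holomorphic in a strip and tends to $\Omega_0$ at infinity there. Near $0$ it is a holomorphic function of $z\cdot z$ with a simple zero. Therefore
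\[
n-1=\tilde n|x|^2,\qquad nw^2-d(0)=\tilde d\cdot x,
\]
where $\tilde n$ and the components of $\tilde d$ are bounded and holomorphic in a thin strip.

Any such function $h$ remains bounded on $L^2$ after conjugation by $e^\varphi$ or by $We^\varphi$. To see this, note that $e^{y\cdot D}he^{-y\cdot D}=h(x-iy)$. So the norm of $h$ between two unit frequency squares decays exponentially in their distance, while $\varphi$ has a small Lipschitz constant.

We now estimate the three terms in \eqref{reduce}. We have $(T-aR^2)u=\eta_0aR^2u'$ with $u'=Eu'$ and $\|u'\|\leq1$. Since $\nu\geq R$, the first two terms, multiplied by $e^\varphi$, have norm $\lesssim(\eta_0+R^2)\mathcal N$. For the last term write
\[
nK-aW=(M+|D|)^{-\beta}\,\tilde d\cdot x+K_1,\qquad K_1:=nw\Lambda^{-\beta}w-(M+|D|)^{-\beta}nw^2 .
\]
The kernel of $K_1$ is
\[
(2\pi)^{-2}\int\widehat{nw}(\xi-\zeta)\big[|\zeta|^{-\beta}-(M+|\xi|)^{-\beta}\big]\widehat w(\zeta-\eta)\,d\zeta=O\big(\la\xi\ra^{-\beta-1}e^{-\sigma'|\xi-\eta|}\big),
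\]
where $\sigma'>0$ is independent of $M$. Consequently
\[
\|e^\varphi(nK-aW)u\|\lesssim\|\la D\ra^{-\beta}e^\varphi(xu)\|+\|\la D\ra^{-\beta-1}e^\varphi u\|\lesssim\mathcal L(u).
\]
We insert these bounds in \eqref{carl} and use \eqref{low}, to obtain
\[
\mathcal N\leq C(\eta_0+R^2+\epsilon_1)\mathcal N+C'_{\epsilon_1}\|\one_{\{|D|\leq M_1\}}E\| .
\]
Fix $\eta_0$ and $\epsilon_1$ small. Then $\mathcal N\lesssim\|\one_{\{|D|\leq M_1\}}E\|$ for small $R$. On the other hand, along the sequence in \eqref{mass},
\[
\mathcal N\gtrsim R^3e^{\varphi(Y\xi_\ast)}\geq R^3e^{-(S_\ast+\epsilon)R^{-\varkappa}} .
\]
Taking adjoints completes the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th1}}
Part (i) is Proposition \ref{eig}. For $g\in\Sc\cap X^c$ and $s>j+1$, the function $t^j\la A\ra^{-s}e^{-itT}g$ is integrable in $t$ by \eqref{dec}. Fourier inversion gives $\la A\ra^{-s}\Pi_g\in C^j(\R;L^2)$. Pairing with $\la A\ra^sg$ shows that the spectral measure of $g$ is absolutely continuous. Such $g$ are dense in $X^c$, because $X^p\subset\Sc$. The spectrum on $X^c$ is therefore absolutely continuous, and it equals the essential spectrum $[0,\Omega_0]$. Since $\Pi_g$ vanishes outside this interval, it is flat at the endpoints. \qed

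\subsection{Proof of Theorem \ref{th2}}
We apply \eqref{dec} to each mode in \eqref{evol} and sum the squares. For $G_n(t):=T^{-n}g(t)$ this gives
\begin{equation}\label{Gn}
\|\la A\ra^{-s}G_n(t)\|\lesssim_{s,n}\la t\ra^{-s}\|g_0\|_{(m)} .
\end{equation}

{\bf Step 1: damping.} We have $\|\la A\ra^s(wf)\|\lesssim\|f\|_{H^s}$, directly for integer $s$ and by interpolation otherwise. By duality, $\|wG\|_{H^{-s}}\lesssim\|\la A\ra^{-s}G\|$. If $G\in X$ then $\int wG=0$, so
\[
|\widehat{wG}(\xi)|\lesssim|\la G,w(e^{ix\cdot\xi}-1)\ra|\lesssim|\xi|\,\|\la A\ra^{-s}G\|\qquad\text{for }|\xi|\leq1 .
\]
As $|\xi|^{1-\beta}$ is locally square integrable, we conclude that
\begin{equation}\label{neg}
\|wG\|_{H^{-s}}+\|\Lambda^{-\beta}wG\|_{H^{\beta-s}}\lesssim_s\|\la A\ra^{-s}G\| .
\end{equation}
Together with \eqref{Gn} this proves \eqref{damp}.

{\bf Step 2: the final distribution and optimality.} By \eqref{Gn} and density, $g(t)\rightharpoonup0$ for every $g_0\in X^c$. The operator $F(T)-F(b)$ is compact for polynomials $F$, and hence for continuous $F$. The flow is unitary and commutes with $T$. Therefore
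\begin{equation}\label{final}
\lim_{t\to\infty}\int F(b(x))|g(t,x)|^2\,dx=\la F(T)g_0,g_0\ra,\qquad g_0\in X^c .
\end{equation}
Since the spectral measure of $g_0$ has no atoms, $F$ may also have finitely many jumps.

Now let $g_0\in\Sc\cap X^c$ and $g_{0,k}\neq0$. By \eqref{final} there is a radial $\chi\in C_0^\infty(\R^2\setminus\{0\})$ such that $\|\chi\theta_k(t)\|\gtrsim1$ for large $t$. By \eqref{prop}, $\|\chi\theta_k(t)\|_{H^1}\lesssim\la t\ra$. Interpolation gives
\[
\|\psi(t)\|_{H^{\beta-s}}\geq\|\theta(t)\|_{H^{-s}}\gtrsim\|\chi\theta_k(t)\|_{H^{-s}}\gtrsim\la t\ra^{-s}
\]
for large $t$. For bounded $t$ the lower bound follows by continuity.

{\bf Step 3: depletion.} We may assume $t\geq1$. Let $\varrho=(b+t^{-\beta/2})^{1/2}$. We claim that, for all $j,n\geq0$ and some $m=m(j,n)$,
\begin{equation}\label{ind}
\|\varrho^{-2j}G_n(t)\|\lesssim_{j,n}\|g_0\|_{(m)} .
\end{equation}
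This implies \eqref{depl}, on taking $n=0$ and $j$ large. The case $j=0$ is \eqref{Gn}. For the induction step we use $G_n=bG_{n+1}+KG_{n+1}$. The first term is acceptable because $b\leq\varrho^2$.

In the second term we split $\Lambda^{-\beta}$ by a smooth cutoff at frequency $\nu=t^{1/2}$. By \eqref{Gn} and \eqref{neg}, the low frequency part has $L^2$ norm $\lesssim\nu^st^{-s}\|g_0\|_{(m)}$ for every $s$. This beats any power of $\varrho^{-1}\leq t^{\beta/4}$.

The high frequency part of $\Lambda^{-\beta}$ is convolution with $\nu^{2-\beta}k_0(\nu x)$, where $\la x\ra^Nk_0\in L^1$ for all $N$. The function $\varrho$ is Lipschitz, uniformly in $t$, and $\varrho\geq t^{-\beta/4}\geq\nu^{-1}$. Thus $\varrho(y)/\varrho(x)\lesssim\la\nu(x-y)\ra$. So the contribution of this part to $\|\varrho^{-2j-2}G_n\|$ is
\[
\lesssim t^{\beta/2}\nu^{-\beta}\|\varrho^{-2j}G_{n+1}\|=\|\varrho^{-2j}G_{n+1}\| .
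\]
This proves \eqref{ind}. \qed

\subsection{Proof of Theorem \ref{th3}}
Apply \eqref{final} to $(1-P)g_0$, with $F(b(x))=d(x)\one_{\{|x|\leq R\}}$. This shows that $\mathcal M(R)$ exists. Since $d(0)>0$ and $T$ has no eigenvalue near $0$, for small $R$ we have
\[
\mathcal M(R)\approx\|\one_{[0,b(R)]}(T)g_0\|,\qquad b(R)=aR^2(1+o(1)).
\]
Hence \eqref{gamow} follows from Proposition \ref{upper}.

By Proposition \ref{lower}, for each $\epsilon>0$ the operators
\[
e^{(S_\ast+3\epsilon)R^{-\varkappa}}\one_{[0,aR^2]}(T):X_k\cap\mathcal A_\sigma\to L^2
\]
have unbounded norms along a sequence $R\to0$. By the Banach--Steinhaus theorem, their values at $g_0$ are unbounded for all $g_0$ in a dense $G_\delta$ set. For such $g_0$ the left side of \eqref{gamow} is at least $-S_\ast-3\epsilon$. Intersecting these sets over $\epsilon=1/j$, $j\geq1$, completes the proof. \qed

\end{document}
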